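# Isomorphism of Ordered Binary Decision Diagrams in Quasipolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ordered binary decision diagram (OBDD) represents a Boolean function by a branching program that reads the variables in a fixed order. We study the problem of deciding whether two given OBDDs compute the same function up to a permutation of the variables, known in circuit design as Boolean matching. We solve it in deterministic time $2^{(\log N)^{O(1)}}$ on inputs of length $N$. To our knowledge, the best previous bound was exponential in the number of variables. A polynomial bound would put graph isomorphism in P.

The algorithm works more generally for read-once oblivious algebraic branching programs over the rationals, and for any given group of permutations and negations of the variables. It finds all isomorphisms in that group, and hence also the symmetry group of a function. The same bound follows for sentential decision diagrams and structured d-DNNFs.

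## 1 Introduction

In 1986, Randal Bryant [Bry86] established ordered binary decision diagrams as a data structure for Boolean functions. Once an order of the variables is fixed, every function has a unique reduced diagram, so equivalence is easy to test. By a result of Fortune, Hopcroft and Schmidt [FHS78], equivalence remains in P when the two diagrams use different orders. The situation changes if we do not know which variable of one diagram corresponds to which variable of the other. This is the *isomorphism problem*. Reduced diagrams do not solve it, because there are $n!$ orders to try and the same function can have entirely different diagrams in different orders.

The complexity of isomorphism has been studied for many representations of Boolean functions. Borchert, Ranjan and Stephan [BRS98] considered circuits, and Agrawal and Thierauf [AT00] showed that formula isomorphism is not $\Sigma_2^p$-complete unless the polynomial hierarchy collapses. Thierauf [Thi98] gave a two-round interactive proof for non-isomorphism of read-once branching programs, which places OBDD isomorphism in NP ∩ coAM. Borchert, Hemaspaandra and Rothe [BHR96] placed the variant in which variables are negated, rather than permuted, in a subclass EP of NP. Luks [Luk99] solved the problem for arbitrary functions of $n$ variables in time $2^{O(n)}$. Böhler, Hemaspaandra, Reith and Vollmer [BHRV02] reduced it to graph isomorphism for Horn, anti-Horn, bijunctive and affine constraints of bounded arity, by listing all constraints that an instance implies. Arvind, Köbler, Kuhnert, Rattan and Vasudev [AKKRV15] obtained a reduction for decision trees of bounded rank, and a subexponential algorithm for all decision trees. Babai's quasipolynomial algorithm [Bab16] speeds up such reductions, but they rely on short constraints or certificates, which OBDDs need not have. The parity function, for example, has an OBDD of width two and implies no nontrivial constraint on fewer than $n$ variables.

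OBDD isomorphism arises in practice when a circuit is matched against a cell library, or verified against a specification with differently named inputs [BD97]. The usual methods try to tell variables apart by signatures, and fall back on search when this fails [MMM02]. We know of no earlier worst-case bound better than $2^{O(n)}$, even for diagrams of polynomial size. Our main result (Theorem 11) is a deterministic algorithm whose running time is quasipolynomial in the size of the diagrams. It allows different variable orders, rational weights, arbitrary finite alphabets and any prescribed group of renamings. It extends to several more succinct representations (Corollary 18).

The algorithm does not compute a normal form. It keeps a coset that contains all isomorphisms and imposes the linear dependencies among the subfunctions of the first function $f$, one level at a time. The main observation (Claim 13) concerns the current group $G$. If the dependencies of the earlier levels hold on the whole orbit $Gf$, then all $G$-translates of the squared error of the next level span a space of quasipolynomial dimension, although there may be exponentially many translates. We show in Section 3 how to find a vector with a quasipolynomial orbit in any such representation of a permutation group (Theorem 5). This orbit gives an instance of string isomorphism, and solving it with Babai's algorithm shrinks the coset.

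## 2 Ordered Branching Programs

We first define the model and recall how its functions are characterized by linear dependencies. Throughout, $\Sigma$ is an alphabet of size $k\ge2$, $[n]=\{1,\dots,n\}$, and logarithms are binary. All algorithms are deterministic.

**Definition 1.**

1. An *ordered program* of width $w$ consists of a permutation $\sigma$ of $[n]$, vectors $\alpha,\beta\in\mathbb Q^w$, and matrices $M_j(s)\in\mathbb Q^{w\times w}$ for $j\in[n]$ and $s\in\Sigma$. It computes the function
$$\varphi(x)=\alpha^{\mathsf T}M_1(x_{\sigma(1)})\cdots M_n(x_{\sigma(n)})\,\beta\qquad(x\in\Sigma^n).$$
2. For $\varphi\colon\Sigma^n\to\mathbb Q$ and $a\in\Sigma^i$, the *subfunction* $\varphi_a\colon\Sigma^{n-i}\to\mathbb Q$ is given by $\varphi_a(y)=\varphi(ay)$.
3. For functions on the same domain, $\langle\varphi,\psi\rangle=\sum_y\varphi(y)\psi(y)$ and $\|\varphi\|^2=\langle\varphi,\varphi\rangle$.

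An OBDD with $w$ nodes is an ordered program of width $w$ over $\{0,1\}$. The vector $\alpha$ marks the source and $\beta$ marks the 1-sink. The matrix $M_j(s)$ moves each node labeled $x_{\sigma(j)}$ to its $s$-successor and leaves the other nodes in place. Ordered programs are also known as tensor trains or matrix product states. If $\Sigma=\{0,\dots,k-1\}$ and $\varphi(x)$ is read as the coefficient of the monomial with exponent vector $x$, they are the read-once oblivious algebraic branching programs (ROABPs).

Given a program for $\varphi$ in *any* order, and $a,a'\in\Sigma^i$, we can compute $\langle\varphi_a,\varphi_{a'}\rangle$ in polynomial time. It equals $(\alpha\otimes\alpha)^{\mathsf T}P_1\cdots P_n(\beta\otimes\beta)$, where
$$P_j=\begin{cases}M_j(a_{\sigma(j)})\otimes M_j(a'_{\sigma(j)})&\text{if }\sigma(j)\le i,\\ \sum_{s\in\Sigma}M_j(s)\otimes M_j(s)&\text{otherwise.}\end{cases}$$

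**Definition 2.** Let $f\ne0$ be computed by a program of width $w$ in the order $x_1,\dots,x_n$.

1. Let $A_0$ consist of the empty word. For $i\in[n]$, choose $A_i\subseteq A_{i-1}\Sigma$ such that the functions $f_a$, $a\in A_i$, form a basis of the span of the functions $f_b$, $b\in A_{i-1}\Sigma$. For each such $b$, write $f_b=\sum_{a\in A_i}c_{b,a}f_a$.
2. The *$i$-th defect* of an arbitrary function $\varphi\colon\Sigma^n\to\mathbb Q$ is
$$q_i(\varphi)=\sum_{b\in A_{i-1}\Sigma}\Big\|\varphi_b-\sum_{a\in A_i}c_{b,a}\varphi_a\Big\|^2 .$$

The equations in part 1 are the characterizing dependencies of Gurjar, Korwar, Saxena and Thierauf [GKST17], which go back to Nisan [Nis91]. The next lemma is essentially their equivalence test.

**Lemma 3.** *In the situation of Definition 2, the following hold.*

1. *$|A_i|\le w$ and $q_i(f)=0$. The value $q_i(\varphi)$ is computable in polynomial time from the program for $f$ and any ordered program for $\varphi$.*
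2. *There are functions $\ell_a\colon\Sigma^i\to\mathbb Q$, $a\in A_i$, such that every $\varphi$ with $q_1(\varphi)=\dots=q_i(\varphi)=0$ satisfies $\varphi(xy)=\sum_{a\in A_i}\ell_a(x)\varphi_a(y)$ for all $x\in\Sigma^i$ and $y\in\Sigma^{n-i}$.*
3. *$A_n$ consists of one word $a^*$, and $f(a^*)\ne0$. If all $n$ defects of $\varphi$ vanish, then $\varphi=\frac{\varphi(a^*)}{f(a^*)}f$.*

*Proof.* Every $f_b$ with $b\in\Sigma^i$ is a linear combination of the $w$ entries of $M_{i+1}(x_{i+1})\cdots M_n(x_n)\beta$. Hence $|A_i|\le w$. We obtain $A_i$ and the $c_{b,a}$ from the Gram matrix of the $f_b$, $b\in A_{i-1}\Sigma$. Expanding the squares expresses $q_i(\varphi)$ through inner products of subfunctions. Since $q_i(f)=0$ by definition, part 1 follows.

For part 2, take $\ell=1$ for the empty word and put $\ell_a(xs)=\sum_{a'\in A_{i-1}}\ell_{a'}(x)\,c_{a's,a}$ for $a\in A_i$. The identity follows by induction, because $q_i(\varphi)=0$ forces $\varphi_{a's}=\sum_ac_{a's,a}\varphi_a$.

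Finally, the $f_a$ with $a\in A_n$ are linearly independent scalars, so they are nonzero and $|A_n|\le1$. Part 2, applied to $f\ne0$, shows that $A_n\ne\emptyset$. It also gives $f=f(a^*)\ell_{a^*}$ and $\varphi=\varphi(a^*)\ell_{a^*}$. ∎

## 3 The Small Orbit Problem for Permutation Groups

Our isomorphism test will produce a linear action of a permutation group, whereas string isomorphism needs an action on a small set. This section shows how to pass from one to the other.

**Definition 4.** An instance of the *small orbit problem* consists of

1. generators of a group $G\le\mathrm{Sym}(m)$, and
2. a representation $\rho\colon G\to\mathrm{GL}_d(\mathbb Q)$ with $d\ge1$, given by a procedure that computes $\rho(\gamma)$ for any $\gamma\in G$ in time at most $\tau$.

The task is to find a nonzero vector of $\mathbb Q^d$ with few images under $G$. We write $L=\log(2md)$.

A typical vector has $|\rho(G)|$ images, and this number can be exponential in $m$. Nevertheless, there is always a much better choice.

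**Theorem 5.** *A nonzero vector of $\mathbb Q^d$ whose orbit has size $2^{O(L^3)}$ exists, and it can be found in time $\tau^{O(1)}2^{O(L^3)}$.*

The proof repeatedly halves a subspace, using the standard case distinction of Clifford theory. Related case distinctions appear in algorithms for matrix groups, such as those of Beals and Babai [BB93]. We need the following tools; see also [Ser03].

**Proposition 6.** *For a group $H\le\mathrm{Sym}(m)$ given by generators, the following can be done in polynomial time.*

1. *Test membership, find at most $m^2$ generators, and compute pointwise stabilizers [FHL80]. For a nontrivial orbit, find a nontrivial primitive action on a system of blocks.*
2. *Compute a composition series, with a faithful permutation representation of each factor [Luk87].*
3. *Compute a chief series, that is, a maximal chain of normal subgroups [Rón90, KL90].*

We always keep generating sets of size at most $m^2$. Suppose that $H$ acts on objects whose images we can compute and compare. By Schreier's lemma, an orbit of size $r$ and generators of the corresponding stabilizer can then be found with $(rm)^{O(1)}$ such operations.

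We also use the following special case of Cameron's theorem on large primitive groups. It depends on the classification of finite simple groups.

**Proposition 7 ([Cam81, Mar02]).** *There is a constant $c$ such that every nonabelian simple primitive group of degree $\mu$ either has order at most $\mu^{c\log\mu}$, or is $\mathrm{Alt}(t)$ with $t\ge7$ acting on the $j$-element subsets of $[t]$ for some $1\le j<t$.*

**Lemma 8.** *Given $H\le\mathrm{Sym}(m)$ and a nonabelian chief factor $K/Z$ of $H$, one can find in polynomial time an element $x\in K\setminus Z$ such that $xZ$ has $m^{O(\log m)}$ conjugates in $H/Z$.*

*Proof.* The group $K/Z$ is a direct product of at most $\log m!\le m^2$ isomorphic nonabelian simple groups, and $H$ permutes these factors. Compute a composition series $1=C_0<C_1<\cdots$ of $K$, and let $C_i$ be its first term not contained in $Z$. Then $C_i\cap Z=C_{i-1}$. Hence $T=C_i/C_{i-1}\cong C_iZ/Z$ is a simple subnormal subgroup of $K/Z$, and so it is one of the direct factors.

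Proposition 6 gives a nontrivial primitive action of $T$ of degree $\mu\le m^{O(1)}$. It is faithful because $T$ is simple. Fix its points one after another, and let $P$ be the last nontrivial pointwise stabilizer. The next stabilizer is trivial and has index at most $\mu$ in $P$, so $|P|\le\mu$. Let $x\in C_i$ be a preimage of a nonidentity element of $P$.

If $|T|\le\mu^{c\log\mu}$, we are done, since $xZ$ has at most $m^2|T|$ conjugates. Otherwise $T$ is $\mathrm{Alt}(t)$ acting on subsets, with $7\le t\le\mu$. The subsets that were fixed cut $[t]$ into cells, and $P$ consists of all even permutations that preserve every cell. If the cells of size at least two cover $u$ points, then $|P|\ge2^{u/2}/2$. Hence $u\le2\log(2\mu)$, and $x$ moves at most $u$ points of $[t]$. Since $\mathrm{Aut}(T)=\mathrm{Sym}(t)$, the element $xZ$ has at most $t^u$ images under automorphisms of $T$. Each direct factor therefore contains at most $t^u$ of its conjugates, which gives at most $m^2t^u=m^{O(\log m)}$ in total. ∎

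By a *joint eigenspace* we mean a nonzero space
$$V=\{v\in\mathbb C^d\mid\rho(x_j)v=\lambda_jv\text{ for }j=1,\dots,r\},\qquad x_j\in G,\ r\ge0 .$$
We store the pairs $(x_j,\lambda_j)$ and discard those that do not lower the dimension, so $r\le d$.

Computing with these spaces is inexpensive. Suppose that a subgroup of $G$ preserves a line in $\mathbb C^d$. It acts on the line as a cyclic group of some order $e$, so a primitive $e$-th root of unity is an eigenvalue of a rational $d\times d$ matrix. The $e$-th cyclotomic polynomial has degree at least $\sqrt{e/2}$, and therefore
$$e\le2d^2. \tag{1}$$
Apply this to $\langle x_1,\dots,x_r\rangle$ and a line in $V$. It shows that all $\lambda_j$ are powers of one root of unity $\zeta$ of order at most $2d^2$, so $V$ is the kernel of an explicit matrix over $\mathbb Q(\zeta)$.

The image $\rho(\gamma)V$ is given by the pairs $(\gamma x_j\gamma^{-1},\lambda_j)$. If $x$ preserves $V$, then it is diagonalizable on $V$, and its eigenspaces there are again joint eigenspaces. We find them by trying all roots of unity of order at most $2d^2$. Thus joint eigenspaces can be moved, compared and split in time $(md\tau)^{O(1)}$. Bit lengths do not accumulate, since every computation starts afresh from matrices $\rho(\gamma)$.

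**Claim 9.** *Let $V$ be a joint eigenspace and let $H=\{\gamma\in G\mid\rho(\gamma)V=V\}$. Suppose that $H$ does not act on $V$ by scalars. Given $V$ and $H$, one can find in time $(md\tau)^{O(1)}$ a joint eigenspace $V'\subseteq V$ that has dimension at most $\frac12\dim V$ and has $2^{O(L^2)}$ images under $H$.*

*Proof.* For $x\in H$, write $\bar x$ for the restriction of $\rho(x)$ to $V$. In an ascending chief series of $H$, let $K$ be the first term that does not act by scalars, and let $Z$ be its predecessor. The elements of $K$ that act by scalars form a normal subgroup of $H$ that contains $Z$ and differs from $K$. This subgroup is therefore $Z$.

First suppose that the maps $\bar x$, $x\in K$, commute. Then $V$ is the direct sum of their common eigenspaces, which we find by splitting along the generators of $K$. There are at least $2$ and at most $d$ of them, and $H$ permutes them because $K$ is normal. Let $V'$ be a smallest one.

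Now suppose that these maps do not all commute. It suffices to find $x\in K\setminus Z$ such that $xZ$ has $r=2^{O(L^2)}$ conjugates in $H/Z$. Indeed, $\bar x$ is then not scalar, and we let $V'$ be a smallest eigenspace of $\bar x$. For $h\in H$, the space $\rho(h)V'$ is an eigenspace of $hxh^{-1}$ on $V$. The set of these eigenspaces depends only on the coset $hxh^{-1}Z$, so $V'$ has at most $rd$ images. There are two cases.

**Case 1:** $K/Z$ is nonabelian. Then Lemma 8 provides $x$.

**Case 2:** $K/Z$ is abelian. Commutators of elements of $K$ act by scalars, so for $x,y\in K$ we have $\bar y\bar x\bar y^{-1}=\chi_x(y)\bar x$ with a scalar $\chi_x(y)$. Each $\chi_x$ is a character of $K$, and $x\mapsto\chi_x$ is a homomorphism. Its kernel consists of those $x\in K$ for which $\bar x$ commutes with all $\bar y$, $y\in K$. This kernel is normal in $H$, contains $Z$, and differs from $K$, so it equals $Z$.

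Representatives of different cosets of $Z$ thus give eigenvectors with different characters for the conjugation action of $K$ on $\mathrm{End}(V)$. Such eigenvectors are linearly independent. Hence $|K/Z|\le d^2$, and any generator $x$ of $K$ outside $Z$ will do. ∎

*Proof of Theorem 5.* Start with $V=\mathbb C^d$ and $H=G$. As long as $H$ does not act on $V$ by scalars, replace $V$ by the space $V'$ of Claim 9, enumerate its orbit under $G$, and replace $H$ by its stabilizer in $G$. The new stabilizer contains the stabilizer of $V'$ in the old group $H$. Each round therefore multiplies the index $|G:H|$ by at most $2^{O(L^2)}$. There are at most $\log d$ rounds, so all orbits that we enumerate have size $2^{O(L^3)}$.

At the end, $H$ acts on $V$ by scalars. Compute a nonzero $v\in V$ with entries in the field $\mathbb Q(\zeta)$ over which $V$ is given. By (1), the stabilizer of $v$ has index at most $2d^2|G:H|$ in $G$. Write $v=\sum_j\zeta^jv_j$ in the power basis of $\mathbb Q(\zeta)$, with $v_j\in\mathbb Q^d$. A rational matrix that fixes $v$ fixes every $v_j$. We output a nonzero $v_j$. ∎

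## 4 The Isomorphism Problem for Ordered Branching Programs

We now turn to the main problem. To treat permutations and negations together, we let renamings act on literals.

**Definition 10.**

1. Let $\Omega=[n]\times\Sigma$ be the set of *literals*. Let $\Gamma$ be the group of those permutations of $\Omega$ that permute the blocks $\{j\}\times\Sigma$.
2. We identify $x\in\Sigma^n$ with the set $\{(j,x_j)\mid j\in[n]\}$. Then $\Gamma$ acts on $\Sigma^n$, and it acts on functions by $(\gamma\varphi)(x)=\varphi(\gamma^{-1}x)$.
3. For $G\le\Gamma$, let $\mathrm{Iso}_G(f,g)=\{\gamma\in G\mid\gamma f=g\}$.

The set $\mathrm{Iso}_G(f,g)$ is empty or a left coset of the symmetry group $\mathrm{Iso}_G(f,f)$. We represent a coset by one of its elements and generators of the group. A program for $\gamma\varphi$ is obtained from one for $\varphi$ by relabeling, which changes the order of the variables but not the size.

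Our main result is the following.

**Theorem 11.** *Given ordered programs for $f,g\colon\Sigma^n\to\mathbb Q$ and generators of a group $G\le\Gamma$, one can compute $\mathrm{Iso}_G(f,g)$ in time $2^{(\log N)^{O(1)}}$, where $N$ is the length of the input.*

The case $f=0$ is recognized and settled by computing $\|f\|^2$ and $\|g\|^2$. So assume $f\ne0$. By renaming the variables throughout the instance, we may also assume that the program for $f$ has the order $x_1,\dots,x_n$. Let $w$ be its width and let $q_1,\dots,q_n$ be the defects of Definition 2. We will shrink $G$ until all defects vanish on the orbit $Gf$.

We begin with a lemma on polynomials. Let $p$ be a vector of multilinear polynomials over $\mathbb Q$ in the variables $t_1,\dots,t_\nu$. Call a set $B$ of variables *$R$-narrow* if
$$p=\sum_{r=1}^Rh_r\,p_r,\tag{2}$$
where the $h_r$ are multilinear polynomials in the variables of $B$ and the $p_r$ are vectors of polynomials in the other variables. There may be exponentially many narrow sets, and the lemma bounds their combined contribution.

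**Lemma 12.** *Consider all points $a\in\mathbb Q^\nu$ that are zero outside some $R$-narrow set. The corresponding vectors $p(a)$ span a space of dimension at most $(\nu+1)^{\log R}$.*

*Proof.* Let $\mathbb F=\mathbb Q(t_1,\dots,t_\nu)$. For a set $J$ of variables, let $\partial_J$ differentiate once with respect to each member of $J$. Let $W$ be the $\mathbb F$-span of the vectors $\partial_Jp$ with $|J|\le\log R$. Its dimension is at most $(\nu+1)^{\log R}$.

We first show that, for every $R$-narrow set $B$, substituting constants for the variables of $B$ turns $p$ into a vector of $W$. This step is the known rank concentration at a generic point [ASS13, FGS18].

Take the decomposition (2) and put $h=(h_1,\dots,h_R)\in\mathbb F^R$. Order the subsets $J\subseteq B$ by the value $\sum_{t_j\in J}2^j$. Call $J$ *redundant* if $\partial_Jh=\sum_{I<J}c_I\,\partial_Ih$ for some $c_I\in\mathbb F$. Differentiating such an equation with respect to a variable $t_j\in B\setminus J$ gives
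$$\partial_{J\cup\{t_j\}}h=\sum_{I<J}\frac{\partial c_I}{\partial t_j}\,\partial_Ih+\sum_{I<J,\ t_j\notin I}c_I\,\partial_{I\cup\{t_j\}}h .$$
All sets on the right precede $J\cup\{t_j\}$. So supersets of redundant sets are redundant.

The vectors $\partial_Jh$ of the nonredundant sets are linearly independent, so there are at most $R$ such sets. All $2^{|J|}$ subsets of a nonredundant set $J$ are nonredundant, and hence $|J|\le\log R$. Thus the derivatives of $h$ of order at most $\log R$ span all its derivatives. By Taylor's formula, for $a\in\mathbb Q^B$,
$$h(a)=\sum_{J\subseteq B}\ \prod_{t_j\in J}(a_j-t_j)\cdot\partial_Jh=\sum_{J\subseteq B,\ |J|\le\log R}c'_J\,\partial_Jh$$
with suitable $c'_J\in\mathbb F$. The $p_r$ do not involve the variables of $B$, so $\sum_rh_r(a)p_r=\sum_Jc'_J\,\partial_Jp\in W$, as claimed.

Now let $p(a^{(1)}),\dots,p(a^{(u)})$ be linearly independent, where $a^{(l)}$ is zero outside the $R$-narrow set $B_l$. Let $p^{(l)}\in W$ result from $p$ by giving the variables of $B_l$ their values in $a^{(l)}$. Setting all variables to zero turns $p^{(l)}$ into $p(a^{(l)})$, simultaneously for all $l$. Hence some $u\times u$ minor of the matrix with columns $p^{(1)},\dots,p^{(u)}$ is a polynomial with a nonzero constant term. These columns are therefore independent over $\mathbb F$, and $u\le\dim W$. ∎

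We apply the lemma to the defects. Put
$$D=(nk^2+1)^{\lceil2\log(kw)\rceil}=2^{O(\log^2N)} .$$

**Claim 13.** *Suppose that $q_1,\dots,q_{i-1}$ vanish on $X=Gf$. For $\gamma\in G$, let $q^\gamma(\varphi)=q_i(\gamma\varphi)$. Then the restrictions of the functions $q^\gamma$ to $X$ span a space of dimension at most $D$.*

*Proof.* For each $j\in[n]$, take a $k\times k$ matrix $T_j$ of new variables, indexed by $\Sigma\times\Sigma$, and let $I$ be the identity matrix of that size. Let $p=(p_\varphi)_{\varphi\in X}$, where
$$p_\varphi=\sum_{z,z'\in\Sigma^n}\varphi(z)\varphi(z')\prod_{j=1}^n(I+T_j)_{z_j,z'_j}.\tag{3}$$
This is a vector of multilinear polynomials in $\nu=nk^2$ variables.

Fix $\gamma\in G$. Let $B\subseteq[n]$ be the set of positions whose blocks $\gamma$ moves to the positions $1,\dots,i$. We write assignments as pairs $(a,y)$ with $a\in\Sigma^B$ and $y\in\Sigma^{[n]\setminus B}$.

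For every $\varphi\in X$, the function $\gamma\varphi$ also lies in $X$. By Lemma 3(2), it is therefore a linear combination of the at most $kw$ fixed functions
$$\ell_b(x_1\cdots x_{i-1})\cdot[x_i=s]\qquad(b\in A_{i-1},\ s\in\Sigma),$$
with coefficients that are functions of $x_{i+1},\dots,x_n$. Undoing the renaming gives
$$\varphi(a,y)=\sum_{r=1}^{kw}\psi_r(a)\,\varphi^{(r)}(y),$$
where the $\psi_r$ depend on $\gamma$ but not on $\varphi$. Substitute this for both factors in (3). We get $(kw)^2$ summands. Each is the product of a multilinear polynomial in the entries of the $T_j$ with $j\in B$, which does not depend on $\varphi$, and a polynomial in the other variables. So the entries of the $T_j$ with $j\in B$ form a $(kw)^2$-narrow set for $p$.

Expanding the squares in Definition 2 shows that $q^\gamma(\varphi)$ is a linear combination, with coefficients independent of $\varphi$, of the numbers
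$$\sum_y\varphi(a,y)\varphi(a',y)\qquad(a,a'\in\Sigma^B).$$
Such a number is the value of $p_\varphi$ at the following point: $T_j=0$ for $j\notin B$, and for $j\in B$ the matrix $I+T_j$ has a one at position $(a_j,a'_j)$ and zeros elsewhere. This point is zero outside the narrow set just found. Hence, for every $\gamma\in G$, the vector $(q^\gamma(\varphi))_{\varphi\in X}$ lies in the one space of Lemma 12 with $R=(kw)^2$. ∎

Claim 13 says that the exponentially large matrix $(q_i(\gamma\delta f))_{\gamma,\delta\in G}$ has rank at most $D$. To compute with it we need a small submatrix of the same rank. We use the following result, which holds for all permutation groups, solvable or not.

**Proposition 14 ([AMNV12]).** *Given generators of $G\le\mathrm{Sym}(m)$, one can compute in polynomial time a multiset $S_0\subseteq G$, closed under inverses, such that all nontrivial eigenvalues of the normalized adjacency matrix of the Cayley graph $\mathrm{Cay}(G,S_0)$ have absolute value at most $1/4$.*

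**Lemma 15.** *Given $G\le\mathrm{Sym}(m)$ and $D\ge2$, one can compute in time $m^{O(\log D)}$ a set $S\subseteq G$ with the following property. For every $u\colon G\to\mathbb Q$ such that the matrix $(u(\gamma\delta))_{\gamma,\delta\in G}$ has rank at most $D$, its $S\times S$ submatrix has the same rank.*

*Proof.* Let $S$ be the multiset of all products of $\lceil\log D\rceil$ elements of $S_0$. It is closed under inverses. The regular representation contains every irreducible representation. So, for every orthogonal representation of $G$, the averages over $S$ and over $G$ differ by at most $4^{-\log D}=D^{-2}$ in operator norm.

Let $r\le D$ be the rank of the matrix; we may assume $r\ge1$. Choose a basis $F_1,\dots,F_r$ of its real row space that is orthonormal for the uniform distribution on $G$, and put $e(\delta)=(F_1(\delta),\dots,F_r(\delta))^{\mathsf T}$. The row space is invariant under left translations, and these preserve the inner product. Hence $e(\gamma\delta)=\theta(\gamma)e(\delta)$ for an orthogonal representation $\theta$.

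The matrices
$$E(\delta)=e(\delta)e(\delta)^{\mathsf T}=\theta(\delta)E(1)\theta(\delta)^{\mathsf T}$$
have average $I$ over $G$. They all have the same trace, so the Frobenius norm of $E(1)$ is $\|e(1)\|^2=r$. Conjugation by $\theta$ is an orthogonal representation for the Frobenius norm. Therefore the average of $E$ over $S$ is within $rD^{-2}<1$ of $I$, and so it is nonsingular. It follows that the vectors $e(\delta)$, $\delta\in S$, span $\mathbb R^r$. In other words, the columns indexed by $S$ span the column space.

The same argument, applied to $\gamma\mapsto u(\gamma^{-1})$, shows that the rows indexed by $S^{-1}=S$ span the row space. A spanning set of rows and a spanning set of columns meet in a submatrix of rank $r$. ∎

The last ingredient is Babai's algorithm for string isomorphism.

**Proposition 16 ([Bab16]; see also [Hel17]).** *Given generators of a permutation group $G$ on a finite set $\Delta$, and two maps $s,s'$ from $\Delta$ to an alphabet, one can compute $\{\eta\in G\mid s'(\eta z)=s(z)\text{ for all }z\in\Delta\}$ in time $2^{(\log|\Delta|)^{O(1)}}$.*

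As in [BHRV02], we obtain a combinatorial isomorphism instance by recording how each function behaves on a family of tests that is closed under the group. Here the family has to be constructed anew for each group.

**Claim 17.** *Suppose that $q_1,\dots,q_{i-1}$ vanish on $Gf$. In time $2^{(\log N)^{O(1)}}$ one can do one of the following:*

1. *establish that $q_i$ vanishes on $Gf$;*
2. *establish that $\mathrm{Iso}_G(f,g)=\emptyset$;*
3. *find $\pi\in G$ and a proper subgroup $G'<G$ such that $\mathrm{Iso}_G(f,g)\subseteq\pi G'$.*

*Proof.* Let $X=Gf$, and let $U$ be the rational span of the functions $q^\gamma$ restricted to $X$. Compute the set $S$ of Lemma 15 and the values $q_i(\gamma\delta f)$ for $\gamma,\delta\in S$. Each value takes polynomial time by Lemma 3(1). By Claim 13, this submatrix has rank $\dim U$. If it is zero, we have outcome 1.

Otherwise choose rows $\gamma_0,\dots,\gamma_d$ and columns $\delta_0,\dots,\delta_d$ of a largest nonsingular submatrix. Then $d<D$, and $q^{\gamma_0},\dots,q^{\gamma_d}$ form a basis of $U$. For any $\gamma\in G$, we find the coordinates of $q^\gamma$ in this basis in time $(ND)^{O(1)}$, by evaluating $q^\gamma$ at $\delta_0f,\dots,\delta_df$ and solving a linear system.

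The group $G$ acts on $U$ by $(\eta F)(\varphi)=F(\eta^{-1}\varphi)$, and $\eta q^\gamma=q^{\gamma\eta^{-1}}$. All $q^\gamma$ have the same mean over $X$. This mean is positive, because $q_i$ is nonnegative and does not vanish on all of $X$. So the members of $U$ with mean zero form an invariant subspace $U_0$ with the basis
$$q^{\gamma_j}-q^{\gamma_0}\qquad(1\le j\le d).$$
The only constant function in $U_0$ is zero. Moreover $U_0\ne0$: if $q_i(\gamma f)>0$, then $q^\gamma-q^{\mathrm{id}}$ lies in $U_0$ and is nonzero at $f$. We can compute the matrix of any $\eta\in G$ on $U_0$ in time $\tau=(ND)^{O(1)}$.

Apply Theorem 5 to this representation, with $m=nk$. We obtain a nonzero element of $U_0$ and enumerate its orbit $O$, which has size $2^{O(\log^6N)}$. Each $F\in O$ is a unique linear combination of $q^{\gamma_0},\dots,q^{\gamma_d}$. We use that combination to evaluate $F$ also on functions outside $X$. Define
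$$s_f(F)=F(f),\qquad s_g(F)=F(g)\qquad(F\in O),$$
and extend both maps to $\Delta=\Omega\cup O$ by a blank symbol. The group $G$ acts faithfully on $\Delta$, so Proposition 16 lets us compute
$$C=\{\eta\in G\mid s_g(\eta F)=s_f(F)\text{ for all }F\in O\}.$$

If $\eta f=g$ with $\eta\in G$, then $g\in X$ and $s_g(\eta F)=(\eta F)(\eta f)=F(f)=s_f(F)$. Hence $\mathrm{Iso}_G(f,g)\subseteq C$. If $C$ is empty, we have outcome 2.

Otherwise $C=\pi G'$, where $G'=\{\eta\in G\mid s_f(\eta F)=s_f(F)\text{ for all }F\in O\}$. Suppose that $G'=G$. Then every $F\in O$ satisfies $F(\eta^{-1}f)=F(f)$ for all $\eta\in G$, so $F$ is constant on $X$. This is impossible for a nonzero member of $U_0$. Thus $G'$ is a proper subgroup, and we have outcome 3. ∎

*Proof of Theorem 11.* Start with $i=1$, and apply Claim 17 as long as $i\le n$. In outcome 1, increase $i$. In outcome 2, return the empty set. In outcome 3, we have
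$$\mathrm{Iso}_G(f,g)=\pi\cdot\mathrm{Iso}_{G'}(f,\pi^{-1}g),$$
so we record $\pi$ and continue with $G'$ and $\pi^{-1}g$ in place of $G$ and $g$. Since $G'f\subseteq Gf$, the hypothesis of Claim 17 still holds. The program for $g$ is only relabeled, and the group is kept as a permutation group on $\Omega$ with at most $|\Omega|^2$ generators. So the instance stays of size $N^{O(1)}$.

Outcome 3 at least halves the order of the group. Hence we apply the claim at most $n+\log(|\Omega|!)+1=N^{O(1)}$ times.

When $i=n+1$, all defects vanish on $Gf$. By Lemma 3(3), $\gamma f=\varepsilon(\gamma)f$ for all $\gamma\in G$, where $\varepsilon(\gamma)=(\gamma f)(a^*)/f(a^*)$. The map $\varepsilon$ is a homomorphism from a finite group to $\mathbb Q^\times$, so its values are $\pm1$. If some defect of $g$ is nonzero, then $g\notin Gf$ and we return the empty set. Otherwise $g=cf$ with $c=g(a^*)/f(a^*)$, and
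$$\mathrm{Iso}_G(f,g)=\{\gamma\in G\mid\varepsilon(\gamma)=c\}.$$
We compute this set in polynomial time from the action of $G$ on $\{f,-f\}$, and multiply it on the left by the product of the recorded elements. ∎

Two Boolean functions are *NPN-equivalent* if one results from the other by permuting the variables, negating some of them, and possibly negating the output.

**Corollary 18.**

1. *Isomorphism and NPN-equivalence are decidable in quasipolynomial time for Boolean functions given by OBDDs, by DNFs with pairwise disjoint terms, by sentential decision diagrams, or by structured d-DNNFs. Generators of the symmetry group can be computed within the same bound. The two inputs need not share a variable order or variable tree.*
2. *Given two ROABPs over $\mathbb Q$, with their univariate entries written as coefficient lists, one can decide in quasipolynomial time whether their polynomials agree up to a permutation of the variables.*

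*Proof.* Part 2 and the case of OBDDs follow from Theorem 11 and the remarks after Definition 1. We take $G=\Gamma$ if negations are allowed, and the subgroup that only permutes positions otherwise. Negation of the output is handled by a second run with $1-g$, whose width is larger by one. A DNF with disjoint terms is the sum of its terms, so it has an ordered program with diagonal matrices.

Sentential decision diagrams are special structured d-DNNFs. A structured d-DNNF is a circuit built from literals, $\vee$-gates and binary $\wedge$-gates, given together with a binary tree whose leaves are the variables. The inputs of each $\vee$-gate are mutually exclusive. The two inputs of each $\wedge$-gate take their variables from the left and the right subtree of some node, respectively. Bollig and Buttkus [BB19] gave a quasipolynomial simulation by unambiguous OBDDs, and we recall the argument in the form that we need.

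Eliminate constants, and let $s$ be the number of gates. For a node $v$ of the tree, let $\Phi_v$ be the vector that lists the constant $1$ and all gates whose variables lie below $v$. Let $v$ have children $l$ and $r$. Each entry of $\Phi_v$ is an entry of $\Phi_l\otimes\Phi_r$, or it is an $\vee$-gate and hence the sum of its inputs. So $\Phi_v$ is an explicit linear function of $\Phi_l\otimes\Phi_r$.

Say that $r$ has at most as many leaves as $l$. To write $\Phi_v$ as a product of matrices, take the matrices for $\Phi_l$, followed by the matrices for $\Phi_r$ tensored with an identity matrix of order at most $s+1$. Then absorb the linear function into the last matrix. The width is multiplied by $s+1$ only when we pass to the smaller child, so it is at most $(s+1)^{1+\log n}$. Theorem 11 applied to the resulting programs still takes quasipolynomial time. ∎

Finally, we record the easy lower bound.

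**Proposition 19.** *Graph isomorphism is polynomial-time many-one reducible to OBDD isomorphism.*

*Proof.* For a graph $([n],E)$, take the Boolean function that is true exactly on the characteristic vectors of the edges. The prefix tree of these vectors gives an OBDD with at most $n|E|+2$ nodes. A permutation of $[n]$ is an isomorphism of two graphs exactly when it is an isomorphism of their functions. ∎

Thus the bound of Theorem 11 cannot be made polynomial without putting graph isomorphism in P. We have not tried to optimize its exponent. The proof does not cover read-once branching programs whose variable order depends on the path, since Lemma 3 needs a fixed order.
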